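\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ztr}{\mathbb{Z}^{\mathrm{tr}}}
\newcommand{\Qtr}{\mathbb{Q}^{\mathrm{tr}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Gal}{Gal}

\title{On Integral Adding Machines and Julia Robinson Numbers}
\author{Claude}
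\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real number $t\ge 4$ is the Julia Robinson number of the ring of integers of a totally real field, and that the infimum defining this number can be either attained or not. This answers a question raised by J.~Robinson in 1962. The fields are generated by eigenvalues of adding machines with integral weights, which are confined to non-autonomous filled Julia sets. A separate argument shows that the natural numbers are nevertheless definable in every ring of algebraic integers contained in a finite extension of a totally real field.
\end{abstract}

\section{Introduction}

Totally real algebraic integers, that is, roots of monic integer polynomials having only real zeros, have been tied to potential theory since the work of Fekete. They form a ring $\Ztr$, with field of fractions $\Qtr$. Given a subring $\OO\subseteq\Ztr$ and a set $S\subseteq\R$, write
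$$ \OO(S) := \{\alpha\in\OO : \text{ all conjugates of $\alpha$ over $\Q$ lie in } S\}. $$
Fekete \cite{Fe} proved that $\Ztr(E)$ is finite for every compact set $E$ of logarithmic capacity $\capa(E)<1$. Conversely, R.~M.~Robinson \cite{RR} proved that $\Ztr(U)$ is infinite for every open set $U\subseteq\R$ with $\capa(U)>1$. The capacity of an interval is a quarter of its length, and the critical interval $(0,4)$ contains all conjugates of $2+2\cos(2\pi/n)$ for every $n\ge3$.

\paragraph{}
In 1962, J.~Robinson \cite{JR} related these sets to the decision problem. To a subring $\OO\subseteq\Ztr$ one associates
$$ J(\OO) := \{\, t\in(0,+\infty] : \ \OO((0,t)) \text{ is infinite}\,\}. $$
Its infimum, which is at least $4$, is now called the \emph{Julia Robinson number} of $\OO$. She showed that if this infimum is a minimum, then the set $\Z_+$ of non-negative integers is first-order definable in $\OO$, so that the theory of $\OO$ is undecidable. She asked whether the infimum is a minimum for the ring of integers $\OO_L$ of every totally real field $L\subseteq\Qtr$. In her examples the value is $4$ or $+\infty$.

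Vidaux and Videla \cite{VV} raised the problem of finding all the possible values. Using nested square roots $x_{r+1}=\sqrt{\nu+x_r}$, they constructed subrings of $\Ztr$ for which the infimum is not attained, but these are not known to be the full rings of integers of their fraction fields. They also extended Robinson's criterion to rings with the \emph{isolation property}. This means that $J(\OO)=(t,+\infty]$ and that, for some $t''>t$, the set $\OO((0,t''))\setminus\OO((0,t'))$ is finite for all $t'\in(t,t'')$.

For full rings of integers, Castillo, Vidaux and Videla \cite{CVV} found fields with $J(\OO_L)$ different from both $[4,+\infty]$ and $\{+\infty\}$. Gillibert and Ranieri \cite{GR} obtained a countable unbounded family of Julia Robinson numbers, all of them minima. Pazuki, Technau and Widmer \cite{PTW} solved the analogous problems with discs in place of intervals, by means of radical towers, which are not totally real. To our knowledge, the totally real problems have remained open.

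\paragraph{}
The nested square roots above form a backward orbit of the single polynomial $z^2-\nu$. When $\nu=(1-p)/p^2$, its filled Julia set is, up to an affine map, the spectrum of the binary \emph{stochastic adding machine} of Killeen and Taylor \cite{KT}, in which each carry succeeds with probability $p$. Messaoudi and Valle \cite{MV}, and then Caprio, Messaoudi, Tsokanos and Valle \cite{CMTV}, let the base $d_r$ and the probability $p_r$ depend on the level $r$. The eigenvectors of their machine are the digit products
\begin{equation}\label{eq:source}
v_\lambda(n)=\prod_{r\ge1}\iota_\lambda(r)^{a_r(n)},
\qquad
\iota_\lambda(r+1)=\frac{\iota_\lambda(r)^{d_r}-(1-p_{r+1})}{p_{r+1}},
\end{equation}
where $\iota_\lambda(1)$ is affine in $\lambda$ and the $a_r(n)$ are the digits of $n$ in the Cantor system of numeration with bases $(d_r)$. Thus $v_\lambda(n)$ is a polynomial of degree exactly $n$ in $\lambda$, and all these polynomials are bounded on one non-autonomous filled Julia set.

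\paragraph{}
The present paper uses polynomials of a similar form, with integral weights in place of probabilities, to construct totally real fields. It turns out that any number $c\ge1$ can play the role of the critical capacity in the theorems of Fekete and R.~M.~Robinson.

\begin{theorem}\label{thm:main}
Let $t\ge4$ be a real number. There exist totally real fields $L$ and $L'$ such that
$$ J(\OO_L)=[t,+\infty] \qquad\text{and}\qquad J(\OO_{L'})=(t,+\infty], $$
and $\OO_{L'}$ does not have the isolation property. Moreover, each ring $\OO\in\{\OO_L,\OO_{L'}\}$ satisfies the following:
\begin{enumerate}
\item $\OO(E)$ is finite for every compact set $E\subseteq\R$ with $\capa(E)<t/4$;
\item $\OO(U)$ is infinite for every open set $U\subseteq\R$ with $\capa(U)>t/4$.
\end{enumerate}
\end{theorem}

Every set $J(\OO)$ is a final segment of $[4,+\infty]$, and $J(\Z)=\{+\infty\}$. Theorem \ref{thm:main} therefore gives a complete list.

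\begin{corollary}
As $L$ ranges over the totally real fields, the sets $J(\OO_L)$ are exactly $\{+\infty\}$ and the intervals $[t,+\infty]$ and $(t,+\infty]$ with $4\le t<+\infty$. In particular, J.~Robinson's question has a negative answer.
\end{corollary}

The main obstacle in constructions of this kind is the control of the whole ring of integers of a tower of fields. Here this ring is never computed. Instead, the last carry of a finite adding machine is allowed to fail in many different ways. The resulting eigenvalues generate more fields than there are algebraic integers of the same degree on any set of smaller capacity. The device of perturbing an oscillating polynomial goes back to R.~M.~Robinson \cite{RR}, following Fekete and Szeg\H{o} \cite{FS}. Our lower and upper counts have precedents for Weil polynomials in \cite{DH} and \cite{LT}, respectively.

\paragraph{}
Neither the criterion of \cite{JR} nor that of \cite{VV} applies to the rings $\OO_{L'}$. The next result shows that the conclusion sought by J.~Robinson holds without any hypothesis, and that it survives finite extensions.

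\begin{theorem}\label{thm:def}
Let $N$ be a finite extension of $\Qtr$. There is a parameter-free formula in the language of rings that defines $\Z_+$ in every subring of $\OO_N$. In particular, every ring of totally real algebraic integers has an undecidable first-order theory, and so does the ring of integers of every finite extension of a totally real field.
\end{theorem}

Outside the totally real case, the closest results known to us are those of Springer \cite{Sp} and of Mazur, Rubin and Shlapentokh \cite{MRS}. The former treats $\Qtr(i)$ and certain other totally imaginary quadratic extensions, under assumptions involving the Julia Robinson number. The latter define $\Z$ in the rings of integers of a large class of fields, singled out by a restriction on the degrees of their subfields.

The proof of Theorem \ref{thm:def} does not involve Julia sets. It combines G\"odel's coding by divisibility, as used in \cite{JR}, with the principle that a congruence and an archimedean bound force an equality, as in \cite{DL}. The passage to finite extensions adapts a formula on units from \cite{MRS}.

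\paragraph{}
Section \ref{sec:machine} introduces the integral adding machine and locates its eigenvalues. Both theorems are proved in Section \ref{sec:proofs}, apart from two auxiliary lemmas which are deferred to Section \ref{sec:appendix}.

\section{Definition of the Integral Adding Machine}\label{sec:machine}

Preimages under polynomials are always taken in $\C$. A \emph{seed} is a pair $(f,R)$, where $f\in\Z[z]$ is monic of degree $d\ge2$, $R$ is a positive integer, and $f^{-1}([-2R,2R])\subseteq\R$. Given a seed, set $f_1=f$, $d_1=d$, $R_1=R$, and
$$ d_r=2,\qquad R_r=R_{r-1}^2,\qquad f_r(z)=z^2-2R_r\qquad\text{for } r\ge2. $$
Let $\tilde f_0(z)=z$ and $\tilde f_r=f_r\circ\dots\circ f_1$. This is a monic integer polynomial of degree $q_r=d_1\cdots d_r$, where $q_0=1$. With $\rho:=R^{1/d}$, one has $R_r=\rho^{q_r}$ for $r\ge1$.

The rescaled orbit $\iota_\lambda(r+1):=\tilde f_r(\lambda)/(2R_r)$, defined for $r\ge1$, satisfies $\iota_\lambda(r+1)=2\iota_\lambda(r)^2-1$ for $r\ge2$. This is the recursion in \eqref{eq:source} with base $2$ and probability $1/2$. The filled Julia set of $2z^2-1$ is $[-1,1]$, and it is completely invariant. Hence the non-autonomous filled Julia set
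$$ \EE:=\{\lambda\in\C:\ (\iota_\lambda(r))_{r\ge2}\text{ is bounded}\} $$
satisfies
\begin{equation}\label{eq:julia}
\EE=\tilde f_r^{-1}([-2R_r,2R_r])\subseteq\R\qquad\text{for every } r\ge1.
\end{equation}

\paragraph{}
Expand $n\in\Z_+$ as $n=\sum_{r\ge1}a_r(n)q_{r-1}$ with $0\le a_r(n)<d_r$. In analogy with \eqref{eq:source}, define
$$ v_n:=\prod_{r\ge1}\tilde f_{r-1}^{\,a_r(n)}\in\Z[z], $$
where the exponents denote ordinary powers. The polynomial $v_n$ is monic of degree $n$, so $(v_n)_{n\ge0}$ is a basis of $\Z[z]$. Note that $v_{q_r}=\tilde f_r$.

Put $C:=\max_{\lambda\in\EE}\max\{1,|\lambda|/\rho\}^d$. By \eqref{eq:julia}, one has $|\tilde f_s|\le2\rho^{q_s}$ on $\EE$ for $s\ge1$. Multiplying over the digits gives
\begin{equation}\label{eq:bound}
|v_n(\lambda)|\le C\,2^{r-1}\rho^n\le C\,q_r\,\rho^n\qquad\text{for }\lambda\in\EE,\ r\ge1,\ 0\le n<q_r.
\end{equation}

In this basis, multiplication by $z$ adds one to the index, with fallible carries. To see this, write $f(z)=z^d-\sum_{a<d}b_az^a$. Let $s_n=\min\{r: a_r(n)\ne d_r-1\}$ be the counter of $n$, and let $T_s(n)$ be obtained from $n$ by setting its first $s$ digits to zero. If $s_n=1$, then $zv_n=v_{n+1}$. If $s_n\ge2$, the identities $\tilde f_{s-1}^{\,2}=\tilde f_s+2R_s$ for $s\ge2$ yield
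$$ z\,v_n=v_{n+1}+\sum_{a=0}^{d-1}b_a\,v_{T_1(n)+a}+\sum_{s=2}^{s_n-1}2R_s\,v_{T_s(n)}. $$
The \emph{integral adding machine} is the integer matrix whose $n$-th row lists the coordinates of $zv_n$.

\paragraph{}
Now fix $q=q_r$ with $r\ge1$, and a vector $\bc=(c_0,\dots,c_{q-1})\in\R^q$. Keep only the states $0,\dots,q-1$, and replace the overflow $q-1\to q$ by a jump to each state $n$ with weight $c_n$. The resulting $q\times q$ matrix $S_\bc$ represents multiplication by $z$ modulo
$$ P_\bc:=\tilde f_r-\sum_{n=0}^{q-1}c_nv_n. $$
Consequently, $P_\bc$ is its characteristic polynomial.

\begin{example}
For the seed $(z^2-2R,R)$ and $q=4$, one has $\EE=[-2\sqrt R,2\sqrt R]$ and
$$ S_\bc=\begin{bmatrix}0&1&0&0\\ 2R&0&1&0\\ 0&0&0&1\\ 2R^2+c_0&c_1&2R+c_2&c_3\end{bmatrix}. $$
\end{example}

The eigenvalues are located by counting sign changes. For $h>0$, call a compact interval an \emph{$h$-crossing} of a real polynomial $P$ if $P\le-h$ at one endpoint and $P\ge h$ at the other.

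\begin{lemma}\label{lem:osc}
Let $P$ be a real polynomial of degree $n\ge1$, and let $h>0$.
\begin{enumerate}
\item If $P$ has $n$ $h$-crossings with pairwise disjoint interiors, then $P^{-1}([-h,h])$ lies in their union.
\item Suppose that $Y:=P^{-1}([-h,h])\subseteq\R$. If $Q$ is a real polynomial with $\deg Q<n$ and $|Q|\le h/2$ on $Y$, then $(P+Q)^{-1}([-h/2,h/2])\subseteq Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $-h<w<h$, the polynomial $P-w$ has a root inside each crossing, and hence no other root. The values $w=\pm h$ follow by continuity of the roots. This proves (1).

In (2), $P$ has no critical value in $(-h,h)$, since otherwise $Y$ would contain non-real points near the corresponding critical point. Thus $P^{-1}((-h,h))$ consists of $n$ disjoint open intervals, each mapped homeomorphically onto $(-h,h)$. Their closures are $h/2$-crossings of $P+Q$, and (1) applies.
\end{proof}

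\begin{lemma}\label{lem:eig}
Suppose that
\begin{equation}\label{eq:weights}
|c_n|\le\Theta_n:=\frac{\rho^{q-n}}{Cq^2}\qquad\text{for } 0\le n<q.
\end{equation}
Then all eigenvalues of $S_\bc$ belong to $\EE$.
\end{lemma}

\begin{proof}
By \eqref{eq:bound}, one has $|\sum_{n<q}c_nv_n|\le\rho^q=R_r$ on $\EE$. In view of \eqref{eq:julia}, Lemma \ref{lem:osc}(2) applies with $P=\tilde f_r$ and $h=2R_r$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

The fields of Theorem \ref{thm:main} are built one level at a time. The passage from one level to the next is the following proposition, proved in Section \ref{sec:prop}. The levels are assembled in Section \ref{sec:tower}, and Section \ref{sec:def} deals with definability.

\begin{proposition}\label{prop:step}
Let $K$ be a totally real number field, let $U\subseteq\R$ be open, and let $E_1,\dots,E_s\subseteq\R$ be compact, where $s\ge0$. Assume that
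$$ \capa(U)>\max\{1,\capa(E_1),\dots,\capa(E_s)\}. $$
Then there exists $\alpha\in\Ztr(U)\setminus K$ such that $\OO_{K(\alpha)}(E_j)\subseteq K$ for $1\le j\le s$.
\end{proposition}

The capacity of an open subset of $\R$ is the supremum of the capacities of its compact subsets. Write $\|\cdot\|_E$ for the supremum norm on a non-empty compact set $E\subseteq\R$. The following standard facts will be used; see \cite[Sections 5.1 and 5.5]{Ra}.
\begin{itemize}
\item[(C1)] Every monic polynomial $Q$ of degree $n\ge1$ satisfies $\|Q\|_E\ge\capa(E)^n$.
\item[(C2)] There are monic real polynomials $Q_n$ of degree $n$ with $\|Q_n\|_E^{1/n}\to\capa(E)$.
\item[(C3)] If compact sets $E_n$ decrease to $E$, then $\capa(E_n)\to\capa(E)$.
\end{itemize}

\subsection{Proof of Proposition \ref{prop:step}}\label{sec:prop}

For an element $x$ of a totally real number field $K$ of degree $k$, set $\|x\|:=\max_\sigma|\sigma x|$, where $\sigma$ runs over the embeddings $K\to\R$. Two elementary lattice point estimates are needed.
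\begin{itemize}
\item[(L1)] A subset of $\OO_K$ of diameter at most $T$ has at most $(T+1)^k$ elements.
\item[(L2)] For each integer $M\ge1$ there is $\Omega>0$ such that, for all $T>0$, at least $(T/\Omega)^k$ elements $x\in M\OO_K$ satisfy $\|x\|\le T$.
\end{itemize}
For (L1), cover the image of the set in $\R^k$ by $(\lfloor T\rfloor+1)^k$ half-open unit cubes. Each contains at most one point, since a non-zero algebraic integer has a conjugate of modulus at least $1$. For (L2), take a $\Z$-basis $(\omega_i)$ of $M\OO_K$, put $\Omega=\sum_i\|\omega_i\|$, and use integer coefficients of modulus at most $T/\Omega$.

The first lemma provides a seed. It is a form of the theorem of R.~M.~Robinson \cite{RR}; the appendix contains a proof of the exact statement required here.

\begin{lemma}\label{lem:seed}
Let $U\subseteq\R$ be open, let $1<\gamma<\capa(U)$, and let $M\ge1$ be an integer. There is a seed $(f,R)$, with $d=\deg f$, such that
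$$ f^{-1}([-2R,2R])\subseteq U,\qquad R>\gamma^d,\qquad M\mid R,\qquad f\equiv z^d\pmod M. $$
\end{lemma}

From a single seed, the adding machine produces a large number of fields.

\begin{lemma}\label{lem:many}
Let $K$ be a totally real number field of degree $k$, let $U\subseteq\R$ be open, and let $1<\gamma<\capa(U)$. There is $\rho>\gamma$ such that, for infinitely many integers $q$, there exist at least
$$ \rho^{kq^2/2}\,e^{-O(q\log q)} $$
distinct fields $K(\alpha)\subseteq\R$ with the following properties: $\alpha\in\Ztr(U)$, $[K(\alpha):K]=q$, and no field lies strictly between $K$ and $K(\alpha)$. The implied constant does not depend on $q$.
\end{lemma}

\begin{proof}
Choose distinct rational primes $\ell_1,\ell_2$ that are unramified in $K$, and set $M=(\ell_1\ell_2)^2$. Take the seed of Lemma \ref{lem:seed} and use the notation of Section \ref{sec:machine}. Then $\rho>\gamma$ and $\EE\subseteq U$. Since $M$ divides every $R_r$, one has $\tilde f_r\equiv z^{q_r}$, and hence $v_n\equiv z^n$, modulo $M$.

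\paragraph{Part 1: Choice of the weights.}
Let $q=q_r$ be so large that $q\ge3$ and $\Theta_1\ge2M$, with $\Theta_n$ as in \eqref{eq:weights}. Consider all vectors
$$ \bc=(\ell_1\ell_2^2,\ \ell_1^2\ell_2,\ 0,\dots,0)+(x_0,\dots,x_{q-1}),\qquad x_n\in M\OO_K,\quad\|x_n\|\le\Theta_n/2. $$
By (L2), their number is at least
\begin{equation}\label{eq:count}
\prod_{n=0}^{q-1}\Big(\frac{\Theta_n}{2\Omega}\Big)^k=\rho^{kq(q+1)/2}\,(2\Omega Cq^2)^{-kq}.
\end{equation}
For each $\bc$, choose an eigenvalue $\alpha_\bc$ of $S_\bc$. It is an algebraic integer. Each of its conjugates over $\Q$ is an eigenvalue of $S_{\sigma\bc}$ for some embedding $\sigma:K\to\R$, and every $\sigma\bc$ satisfies \eqref{eq:weights}. Lemma \ref{lem:eig} therefore gives $\alpha_\bc\in\Ztr(\EE)\subseteq\Ztr(U)$.

\paragraph{Part 2: Absence of intermediate fields.}
By construction,
$$ P_\bc\equiv z^q-\ell_1^2\ell_2\,z-\ell_1\ell_2^2\pmod{M\OO_K}. $$
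This polynomial is Eisenstein at any prime of $K$ above $\ell_1$, so it is irreducible over $K$.

At a prime above $\ell_2$, the coefficient of $z$ has valuation $1$, while all the other non-leading coefficients have valuation at least $2$. The Newton polygon thus has a side from $(1,1)$ to $(q,0)$. Over the completion, $P_\bc$ is therefore the product of a linear factor and an irreducible factor of degree $q-1$.

It follows that the Galois group of $P_\bc$ over $K$ is transitive, and that it has a subgroup fixing one root and permuting the others transitively. It is then doubly transitive, hence primitive. So $K(\alpha_\bc)/K$ has degree $q$ and no proper intermediate field.

\paragraph{Part 3: Counting the fields.}
Since the $v_n$ are linearly independent, distinct vectors $\bc$ give distinct minimal polynomials $P_\bc$, and so distinct numbers $\alpha_\bc$. By (L1), a totally real field of degree $kq$ contains at most $(\diam\EE+1)^{kq}$ elements of $\Ztr(\EE)$. Dividing \eqref{eq:count} by this quantity proves the lemma.
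\end{proof}

The matching upper bound is obtained from power sums, an idea used for Weil polynomials by Lipnowski and Tsimerman \cite{LT}.

\begin{lemma}\label{lem:few}
Let $K$ be a totally real number field of degree $k$, let $E\subseteq\R$ be compact, and let $\gamma>\max\{1,\capa(E)\}$. For $q\ge2$, the number of $\beta\in\Ztr(E)$ of degree $q$ over $K$ is at most $\gamma^{kq^2/2}e^{O(q\log q)}$.
\end{lemma}

\begin{proof}
One may assume that $E$ is non-empty. By (C2), there are a constant $C'$ and monic real polynomials $Q_j$ of degree $j$ such that $\|Q_j\|_E\le C'\gamma^j$ for all $j\ge1$. By Newton's identities, the minimal polynomial of $\beta$ over $K$ is determined by the power sums
$$ t_j(\beta):=\operatorname{Tr}_{K(\beta)/K}(\beta^j)\in\OO_K,\qquad 1\le j\le q. $$
Suppose that two such numbers $\beta,\beta'$ have the same power sums $t_1,\dots,t_{j-1}$. Given $\sigma:K\to\R$, let $y_1,\dots,y_q$ and $y'_1,\dots,y'_q$ be the roots of the images under $\sigma$ of their minimal polynomials. All these roots lie in $E$. The terms of $Q_j$ of degree less than $j$ cancel in the difference below, so
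$$ \big|\sigma\big(t_j(\beta)-t_j(\beta')\big)\big|=\Big|\sum_{i=1}^qQ_j(y_i)-\sum_{i=1}^qQ_j(y'_i)\Big|\le2C'q\gamma^j. $$
By (L1), once $t_1,\dots,t_{j-1}$ are fixed, at most $(2C'q\gamma^j+1)^k$ values of $t_j$ are possible. The number of $\beta$ is thus at most $q\prod_{j=1}^q(2C'q\gamma^j+1)^k$, which is of the stated size.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Choose $\gamma$ strictly between $\max\{1,\capa(E_1),\dots,\capa(E_s)\}$ and $\capa(U)$. Consider the fields $K(\alpha)$ of degree $q$ over $K$ given by Lemma \ref{lem:many}. If one of them contains a number $\beta\in\Ztr(E_j)\setminus K$, then it equals $K(\beta)$, because it has no intermediate field. By Lemma \ref{lem:few}, this happens for at most $s\,\gamma^{kq^2/2}e^{O(q\log q)}$ of the fields. Since $\rho>\gamma$, some field remains when $q$ is large, and its generator $\alpha$ has the required properties.
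\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:tower}

\paragraph{Part 1: The tower.}
Let $(U_i)_{i\ge1}$ be open subsets of $\R$ of capacity greater than $1$, and let $(E_j)_{j\ge1}$ be compact subsets of $\R$. We construct a totally real field whose ring of integers $\OO$ has two properties:
\begin{itemize}
\item[(a)] $\OO(U_i)\setminus\OO(E_j)$ is infinite whenever $\capa(E_j)<\capa(U_i)$;
\item[(b)] $\OO(E_j)$ is finite whenever $\capa(E_j)<\capa(U_i)$ for all $i$.
\end{itemize}
Take a sequence $(i_r)_{r\ge1}$ in which every positive integer occurs infinitely often, and put $K_0=\Q$. At level $r$, apply Proposition \ref{prop:step} to the field $K_{r-1}$, the open set $U_{i_r}$, and those $E_j$ for which $j\le r$ and $\capa(E_j)<\capa(U_{i_r})$. Let $\alpha_r$ be the number obtained, and set $K_r=K_{r-1}(\alpha_r)$. Let $\OO$ be the ring of integers of the totally real field $\bigcup_rK_r$.

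Under the hypothesis of (a), the numbers $\alpha_r$ with $r\ge j$ and $i_r=i$ are distinct and belong to $\OO(U_i)$. They do not belong to $\OO(E_j)$, since $\alpha_r\notin K_{r-1}$.

Under the hypothesis of (b), one has $\OO_{K_r}(E_j)\subseteq K_{r-1}$ for every $r\ge j$. Descending the tower gives $\OO(E_j)=\OO_{K_{j-1}}(E_j)$, which is finite by (L1).

\paragraph{Part 2: The infimum is not attained.}
Let $(U_i)$ enumerate the finite unions of open intervals with rational endpoints whose capacity exceeds $t/4$. Let $(E_j)$ enumerate all finite unions of compact intervals with rational endpoints, together with $[0,t]$. Let $L'$ be the field given by Part 1.

By (C3), a compact set of capacity less than $t/4$ lies in some $E_j$ of capacity less than $t/4$. Hence (b) gives assertion (1) of the theorem. An open set of capacity greater than $t/4$ contains some $U_i$. Hence (a), used with $E_j=[0,1]$, gives assertion (2).

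In particular, $(t,+\infty]\subseteq J(\OO_{L'})$. On the other hand, (b) applies to $[0,t]$, whose capacity is $t/4$. Therefore $J(\OO_{L'})=(t,+\infty]$. Finally, for all rational $t',t''$ with $t<t'<t''$, property (a) shows that $\OO_{L'}((0,t''))\setminus\OO_{L'}([0,t'])$ is infinite. The isolation property thus fails.

\paragraph{Part 3: The infimum is attained.}
For $t=4$, the field $L=\Qtr$ works, by the classical facts recalled in the introduction. For $t>4$, add the interval $(0,t)$, of capacity $t/4>1$, to the family $(U_i)$ of Part 2, and let $L$ be the resulting field. Assertions (1) and (2) follow as before. The set $\OO_L((0,t))$ is infinite by (a), whereas $\OO_L([0,t'])$ is finite for $t'<t$ by (1). Hence $J(\OO_L)=[t,+\infty]$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:def}}\label{sec:def}

The following lemma, proved in the appendix, reduces the problem to totally real elements. It is not needed when $N=\Qtr$, since one may then take $X=A$.

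\begin{lemma}\label{lem:real}
Let $N$ be a finite extension of $\Qtr$. There is a parameter-free formula which defines, in every subring $A\subseteq\OO_N$, a set $X$ with $\Z_+\subseteq X\subseteq\Ztr$.
\end{lemma}

Fix a subring $A\subseteq\OO_N$, and let $\Pi$ be the set of sums of four squares of elements of $X$. The set $\Pi$ is definable. It contains $\Z_+$ by Lagrange's theorem, and all conjugates of its elements are real and non-negative. With divisibility understood in $A$, consider the formulas
\begin{align*}
\psi(x,m,b):&\quad m\mid b\ \wedge\ \forall y\,\Big[\big(y\in\Pi\ \wedge\ x-y-1\in\Pi\ \wedge\ (m+y)\mid b\big)\rightarrow(m+y+1)\mid b\Big],\\
\varphi(x):&\quad x\in\Pi\ \wedge\ \forall m\,\forall b\,\big[\psi(x,m,b)\rightarrow(m+x)\mid b\big].
\end{align*}
We show that $\varphi$ defines $\Z_+$.

If $x\in\Z_+$ and $\psi(x,m,b)$ holds, then taking successively $y=0,1,\dots,x-1$ gives $(m+x)\mid b$. So $\varphi(x)$ holds.

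Conversely, assume $\varphi(x)$. Since $x\in\Pi$, there is an integer $n\ge1$ with $x\in\Ztr([0,n])$. Put
$$ m=n^{n+1}+1,\qquad b=\prod_{j=0}^n(m+j). $$

\begin{claim}\label{claim}
If $y\in A\cap\Ztr([0,n])$ and $(m+y)\mid b$, then $y\in\{0,1,\dots,n\}$.
\end{claim}

Indeed, $m\equiv-y$ modulo $m+y$, so $m+y$ divides $\prod_{j=0}^n(j-y)$. The quotient is an algebraic integer all of whose conjugates have modulus at most $n^{n+1}/m<1$. It must be zero, and the claim follows.

Now let $y$ satisfy the hypothesis of the implication in $\psi(x,m,b)$. As $y$ and $x-y-1$ belong to $\Pi$, all conjugates of $y$ lie in $[0,n-1]$. By Claim \ref{claim}, $y\in\{0,\dots,n-1\}$, so $(m+y+1)\mid b$. Since also $m\mid b$, the formula $\psi(x,m,b)$ holds. Then $\varphi(x)$ gives $(m+x)\mid b$, and a second use of Claim \ref{claim} yields $x\in\Z_+$.

Thus $(\Z_+,+,\cdot)$ is definable in $A$, and the theory of $A$ is undecidable. \hfill$\square$

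\begin{remark}
\begin{enumerate}
\item The formula $\varphi$ contains universal quantifiers. Theorem \ref{thm:def} therefore does not decide Hilbert's tenth problem over $\Ztr$.
\item The counting argument only excludes algebraic integers from sets of capacity smaller than that of $U$. It does not show whether the full ring of integers of a totally real field can have the isolation property.
\end{enumerate}
\end{remark}

\section{Appendix}\label{sec:appendix}

It remains to prove Lemmas \ref{lem:seed} and \ref{lem:real}.

\begin{proof}[Proof of Lemma \ref{lem:seed}]
A polynomial with rational coefficients is found first. It is then made integral by the correction procedure of \cite{RR}.

\paragraph{Step 1.}
Choose a finite union $E\subseteq U$ of compact intervals with $\kappa:=\capa(E)>\gamma$. Let $g$ be the number of bounded components of $\R\setminus E$, and put $D=\max\{1,\diam E\}$.

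For a large integer $n$, take points $x_0<\dots<x_n$ of $E$ maximizing $\prod_{i<j}|x_i-x_j|$, and set $\omega_j(z)=\prod_{i\ne j}(z-x_i)$. By maximality and (C1), $|\omega_j(x_j)|=\|\omega_j\|_E\ge\kappa^n$. Define
$$ h:=\Big(\sum_{j=0}^n\frac1{|\omega_j(x_j)|}\Big)^{-1}\ge\frac{\kappa^n}{n+1},\qquad P_0:=h\sum_{j=0}^n\frac{\omega_j}{|\omega_j(x_j)|}. $$
The polynomial $P_0$ is monic of degree $n$, and $P_0(x_j)=(-1)^{n-j}h$. So it has exactly one zero inside each interval $[x_{j-1},x_j]$.

At most $g$ of these intervals are not contained in $E$. Dividing $P_0$ by the corresponding linear factors leaves a monic polynomial $P$ of degree $e$, where $n-g\le e\le n$. The other $e$ intervals are $hD^{-g}$-crossings of $P$ contained in $E$.

If $n$ is large, then $e\ge1$ and there is an integer $b$ with $\gamma^n<b<hD^{-g}/2$. In particular, $b>\gamma^e$ and $b\ge2$. After a small change of the non-leading coefficients, $P$ belongs to $\Q[z]$ and the same intervals are $2b$-crossings. Lemma \ref{lem:osc}(1) gives
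$$ Y:=P^{-1}([-2b,2b])\subseteq E\subseteq U. $$

\paragraph{Step 2.}
For $m\ge1$, let $D_m\in\Z[z]$ be the monic polynomial determined by $D_m(w+b^2/w)=w^m+(b^2/w)^m$. It satisfies $D_m(2b\cos\theta)=2b^m\cos m\theta$. Hence $G_m:=D_m\circ P$ satisfies $G_m^{-1}([-2b^m,2b^m])=Y$.

Put $G_0=1$ and $u_{a+ej}:=z^aG_j$ for $0\le a<e$ and $j\ge0$. Then $u_i$ is monic of degree $i$, and $\|u_{a+ej}\|_Y\le C_0b^j$ for some constant $C_0$. Fix an integer $\ell\ge1$ with $MeC_0\le b^\ell$.

In the field of formal series $\Q((1/z))$, the equation $W+b^2/W=P$ has a solution $W=z^e(1+\xi)$ with $\xi\in z^{-1}\Q[[1/z]]$. The difference $G_m-W^m=(b^2/W)^m$ involves only negative powers of $z$. So, for $m>\ell$ and $1\le j\le e\ell$, the coefficient of $z^{em-j}$ in $G_m$ equals that of $z^{-j}$ in $\sum_{i=1}^j\binom mi\xi^i$. This is a polynomial in $m$ with rational coefficients and no constant term. For all $m>\ell$ divisible by a suitable fixed integer, these $e\ell$ coefficients therefore lie in $M\Z$.

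Take such an $m$. Successively for $i=e(m-\ell)-1,\dots,1,0$, add to the current polynomial a multiple $t_iu_i$, with $0\le t_i<M$, so as to bring the coefficient of $z^i$ into $M\Z$. Starting from $G_m$, this produces a monic polynomial $f\in\Z[z]$ of degree $d=em\ge2$, with $f\equiv z^d\pmod M$ and
$$ \|f-G_m\|_Y\le MeC_0\sum_{j<m-\ell}b^j\le MeC_0\,b^{m-\ell}\le b^m. $$
By Lemma \ref{lem:osc}(2), $f^{-1}([-b^m,b^m])\subseteq Y\subseteq U$. Since $b>\gamma^e$, for large $m$ there is a multiple $R$ of $M$ with $\gamma^{em}<R\le b^m/2$. The pair $(f,R)$ is the required seed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:real}]
After enlarging $N$, one may assume that $N=\Qtr F$, where $F\subseteq\C$ is a finite Galois extension of $\Q$ containing $i$ and $\sqrt2$. Then $N$ is Galois over $\Q$. The group $H=\Gal(N/\Qtr)$ embeds by restriction in $\Gal(F/\Q(\sqrt2))$, so $|H|\le[F:\Q]/2$. It contains the complex conjugation $\tau$. Define $\chi:H\to\{\pm1\}$ by $\chi(h)=h(i)/i$.

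\paragraph{Step 1: A relation satisfied by units.}
Let $m$ be a positive integer divisible by $3$, and let $u=1+mz$ be a unit of $\OO_N$, with $z\in\OO_N$. The product $\nu=\prod_{\chi(h)=1}h(u)$ is a unit in $\Qtr(i)$. Hence all conjugates of
$$ \zeta:=\nu/\tau(\nu)=\prod_{h\in H}h(u)^{\chi(h)} $$
have modulus $1$. The algebraic integer $(\zeta-1)/3$ then has all its conjugates of modulus at most $2/3$, so $\zeta=1$. Expanding the product modulo $m^2$ gives
\begin{equation}\label{eq:unit}
\sum_{h\in H}\chi(h)\,h(z)\equiv0\pmod{m\OO_N}.
\end{equation}

\paragraph{Step 2: The formula.}
Let $B=A\otimes_\Z\OO_F$. A $\Z$-basis of $\OO_F$ identifies $B$ with $A^{[F:\Q]}$, the operations being given by integer polynomials that do not depend on $A$. Multiplication defines a ring homomorphism $B\to\OO_N$. Adapting \cite{MRS}, let $X$ be the set of $x\in A$ such that
$$ \forall m\in A\ \ \forall z\in B\ \ \big[\,1+mz\in B^\times\ \rightarrow\ \exists w\in B:\ 1+m(xz+mw)\in B^\times\,\big]. $$
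This is a parameter-free first-order condition on $x$. Expanding $(1+mz)^x$ shows that $\Z_+\subseteq X$. Applying the condition twice in succession shows that $X$ is closed under multiplication.

\paragraph{Step 3: The elements of $X$ are totally real.}
Suppose that $x\in X$ is not totally real. Replacing $A$ and $x$ by their images under an automorphism of $N$, one may assume that $x\notin\R$. The stabilizer $H_x$ of $x$ in $H$ does not contain $\tau$. Therefore the embeddings $h|_F$, $h\in H_x$, define distinct archimedean places of $F$. There are $|H_x|\le[F:\Q]/4$ of them, whereas $F$ has $[F:\Q]/2$ archimedean places.

By Dirichlet's unit theorem, the only linear relations on $\OO_F^\times$ among the logarithms of the archimedean absolute values are multiples of the product formula. Hence there is $\varepsilon\in\OO_F^\times$ such that
$$ \eta:=\prod_{h\in H_x}h(\varepsilon)^{\chi(h)}\qquad\text{satisfies}\qquad|\eta|\ne1. $$
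After replacing $\varepsilon$ by a power, one also has $\varepsilon\equiv\eta\equiv1\pmod3$.

For $j\ge0$, put $m=3^{j+1}$ and write $\varepsilon^{3^j}=1+mz$ with $z\in\OO_F$. For every $e\ge0$ one has $x^e\in X$, so $\OO_N$ has a unit of the form $1+m(x^ez+mw)$ with $w\in\OO_N$. By \eqref{eq:unit},
$$ \sum_{h\in H}\chi(h)\,h(x)^e\,h(z)\equiv0\pmod{m\OO_N}\qquad\text{for all } e\ge0. $$
Combine these congruences using the coefficients of $Q(T)=\prod_{h\in H\setminus H_x}(T-h(x))\in\OO_N[T]$. The terms with $h\notin H_x$ vanish, which leaves $Q(x)\sum_{h\in H_x}\chi(h)h(z)\equiv0$ modulo $m$. Since $\eta^{3^j}\equiv1+m\sum_{h\in H_x}\chi(h)h(z)$ modulo $m^2$, it follows that
\begin{equation}\label{eq:last}
Q(x)\,\big(\eta^{3^j}-1\big)\equiv0\pmod{3^{2j+2}\OO_N}.
\end{equation}

Let $v$ be a real-valued valuation on $N$ with $v(3)=1$. If $v(y-1)\ge1$, then $y^2+y+1=3+3(y-1)+(y-1)^2$ has valuation $1$, so $v(y^3-1)=v(y-1)+1$. Thus \eqref{eq:last} yields
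$$ v(Q(x))+v(\eta-1)+j\ge2j+2\qquad\text{for all } j\ge0. $$
This is impossible, because $Q(x)\ne0$ and $\eta\ne1$. Hence $X\subseteq\Ztr$.
\end{proof}

\end{document}
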